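# Integral points on the moduli of smooth hypersurfaces: a uniform exceptional set for all but finitely many dimensions and degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all pairs $(n,d)$ with $d\ge3$ outside an explicit finite list, we construct a proper closed subset $E$ of the space of smooth hypersurfaces of degree $d$ in $\mathbb P^{n+1}$ with the following property. Over any finitely generated domain of characteristic zero, there are only finitely many smooth hypersurfaces outside $E$, up to projective equivalence. Baldi, Klingler and Ullmo obtained such a set over the rings $\mathbb Z[1/S]$, for $n$ large and $d$ large in terms of $n$.

## 1. Introduction

Let $U_{n,d}$ be the $\mathbb Z$-scheme of smooth hypersurfaces of degree $d\ge3$ in $\mathbb P^{n+1}$. The Shafarevich conjecture predicts that it has finitely many integral points up to projective equivalence. This is known for curves and for a few other small pairs $(n,d)$; see [JL1, JL2]. In general, the best previous results are the following.

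* Lawrence and Venkatesh [LV] proved that $U_{n,d}(\mathbb Z[1/S])$ is not Zariski dense if $n$ is sufficiently large and $d$ is sufficiently large in terms of $n$.
* Ji [Ji] made this explicit. Non-density holds for some degree when $n+1>2000$, and for all $d\ge n+1>500000$.
* Baldi, Klingler and Ullmo [BKU2] proved, in the range of [LV], that one proper closed subset, independent of $S$, contains every component of positive period dimension of the closure of $U_{n,d}(\mathbb Z[1/S])$.

These three results concern only the field $\mathbb Q$. The theorems of Lawrence–Sawin [LS] and Krämer–Maculan [KrM] hold over all number fields, but they use local systems pulled back from abelian varieties, which simply connected hypersurfaces lack. The sparsity theorem of [ELV] does not imply non-density. The passage to finitely generated rings in [JLi] requires non-density over all number fields as an input.

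Define $d_0(n)$ by the following table.

| $n$ | 2 | 3 | 4 | 5 | 6 | 7, 8 | 9 to 16 | $\ge17$ |
|---|---|---|---|---|---|---|---|---|
| $d_0(n)$ | 100 | 15 | 16 | 6 | 7 | 5 | 4 | 3 |

**Theorem A.** *Let $n\ge2$ and $d\ge d_0(n)$. There is a proper closed $\mathrm{PGL}_{n+2}$-stable subset $E\subset U_{n,d,\mathbb Q}$ with the following property. For every finitely generated domain $A$ of characteristic zero, with fraction field $k$, the set $U_{n,d}(A)\setminus E(k)$ lies in finitely many $\mathrm{PGL}_{n+2}(k)$-orbits.*

This strengthens the main theorem of [BKU2] in two ways.

1. It holds for all but finitely many $(n,d)$. It includes surfaces and threefolds of large degree, and cubics of dimension at least $17$. To my knowledge, even non-density over $\mathbb Z[1/S]$ is new in these cases.
2. The same $E$ works for all number fields and all finitely generated rings.

The proof is not specific to projective space.

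**Theorem B.** *Let $Q$ be a smooth projective geometrically connected variety of dimension at least $4$ over a number field $K_0$, and let $\mathcal L$ be ample. For all large $d$, the space of smooth members of $|\mathcal L^d|$ has no Zariski dense set of $S$-integral points over any finite extension of $K_0$.*

We do not prove that $E$ can be taken empty, we do not treat the finitely many pairs with $d<d_0(n)$, and the finiteness is ineffective.

**Method.** We use the $p$-adic period map method of [LV], comparing graded pieces of Galois representations as in [LV, LS, KrM]. As in [BKU2], the set $E$ comes from the algebraicity of the Hodge locus.

The new part is the treatment of Galois representations that may fail to be semisimple. Serre's Frobenius tori give a grading of crystalline cohomology which computes the Hodge numbers of every global subrepresentation. The locus to be bounded then becomes a variety of block triangular matrices. Rank conditions at two complex conjugate places force an approximate Hodge symmetry for subrepresentations. This gives a strong codimension bound using only four Hodge numbers.

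## 2. A general criterion

Let $K_0\subset\mathbb C$ be a number field. Fix the following data over $K_0$:

* a smooth geometrically connected quasi-projective variety $B$;
* a smooth projective morphism $\pi:X\to B$ with geometrically connected fibres of dimension $w$;
* a morphism $X\to Q$ to a smooth projective variety;
* an automorphism $g$ of $X$ over $B$ of finite order (possibly the identity), compatible with an automorphism of $Q$.

Fix a root of unity $\xi$. Let $\mathcal V$ be the $\xi$-eigenspace of $g$ on the orthogonal complement of the image of $H^w(Q)$ in $R^w\pi_*\mathbb C$. The sum of the eigenspaces for the conjugates of $\xi$ is the complexification of a polarizable rational variation of Hodge structure $\mathbb V$, which has an integral structure.

For an irreducible subvariety $Y\subset B_{\mathbb C}$, let $\mathbf H_Y$ be the connected algebraic monodromy group of $\mathbb V$ on the smooth locus of $Y$. It is trivial exactly when the period map is constant on $Y$. Put $\mathbf H=\mathbf H_B$. We assume one of the following.

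* **(S)** $\xi=\pm1$, the cup product is nondegenerate on $\mathcal V$, and the image of $\mathbf H_{\mathbb C}$ in $\mathrm{GL}(\mathcal V)$ is $\mathrm{Sp}(\mathcal V)$ or $\mathrm{SO}(\mathcal V)$.
* **(L)** The image of $\mathbf H_{\mathbb C}$ in $\mathrm{GL}(\mathcal V)$ is $\mathrm{SL}(\mathcal V)$.

Let the integer $m\ge1$ bound the rank of the differential of the period map of $\mathbb V$. Write $i'=w-i$, and put
$$h^i=\operatorname{rk}\operatorname{gr}^i_F\mathcal V,\qquad \epsilon_i=h^i-h^{i'},\qquad I=\{i>w/2:\ h^i\ne0\},$$
$$\delta=\lceil\sqrt{2m}\,\rceil,\qquad \Lambda=\sum_{i\in I}(2i-w),\qquad \theta=\sum_{i\in I}(2i-w)\epsilon_i .$$
In case (S) all $\epsilon_i$ vanish. The numerical hypothesis is:

**(N)** *We have $\epsilon_i\ge0$ for all $i>w/2$, and there are integers $a>b>w/2$ with $h^b\ge h^a>0$, $h^{b'}\ge h^{a'}$ and*
$$(2a-w)\,h^a\ \ge\ 8\delta\Lambda+4\theta. \tag{1}$$

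Note that (1) implies $h^a\ge8\delta$ and $h^{a'}\ge\frac34h^a$.

**Theorem C.** *Assume (N) and one of (S), (L). There is a proper closed subset $E\subset B$ with the following property. Let $K\supset K_0$ be a number field, $S$ a finite set of places, and $\mathcal B$ a finite type model of $B_K$ over $\mathcal O_{K,S}$. Then the period map of $\mathbb V$ is constant on every irreducible component of the Zariski closure of $\mathcal B(\mathcal O_{K,S})$ in $B_K$ that is not contained in $E$.*

## 3. The codimension estimate

A *configuration of type* (L) is a graded complex vector space $D=\bigoplus_{i=0}^wD^i$ with a flag $0=W_0\subseteq\dots\subseteq W_s=D$ of graded subspaces. We put $G=\mathrm{GL}(D)$.

A *configuration of type* (S) has in addition a nondegenerate $(-1)^w$-symmetric form, such that $D^i\perp D^j$ for $i+j\ne w$ and $W_t^\perp=W_{s-t}$. Here $G$ is the isometry group.

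In both cases we use the following notation:

* $L\subset G$ is the subgroup preserving the grading;
* $P\subset G^0$ is the parabolic subgroup preserving $W_\bullet$;
* $P_u$ is its unipotent radical, the subgroup acting trivially on $\operatorname{gr}^WD$;
* $F_0$ is the filtration $F_0^j=\bigoplus_{i\ge j}D^i$, and $\mathcal F=G\cdot F_0$ is its flag variety;
* $e_t^i=\dim(W_t\cap D^i)$.

For $F\in P\cdot F_0$, let $c(F)$ be the codimension of $LP_u\cdot F$ in $\mathcal F$.

**Proposition 3.1.** *Assume (N). Let $D,\bar D$ be configurations of the same type, with flags of the same length, such that $\dim D^i=h^i$ and $\dim\bar D^i=h^{i'}$. Suppose that*
$$\sum_i(2i-w)(e^i_t+\bar e^i_t)=0\quad\text{for all }t. \tag{2}$$
*Then $\max(c(F),c(\bar F))>m$ for all $F\in P\cdot F_0$ and $\bar F\in\bar P\cdot\bar F_0$.*

We first linearize the problem. Let $\mathfrak n\subset\operatorname{Lie}G$ consist of the elements that strictly lower the grading. Write $y_{ij}:D^j\to D^i$, for $i<j$, for the blocks of $y\in\mathfrak n$. Let $\mathfrak p,\mathfrak p_u$ be the Lie algebras of $P,P_u$.

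**Lemma 3.2.** *For $F\in P\cdot F_0$ there is $y_0\in\mathfrak n\cap\mathfrak p$ such that the irreducible constructible set*
$$\mathcal Z=\operatorname{Ad}(L^0)\,(y_0+\mathfrak n\cap\mathfrak p_u)$$
*has codimension at most $c(F)$ in $\mathfrak n$.*

*Proof.* The dimension of $LP_uF$ is the maximal rank of the differential of the map $L^0\times P_u\to\mathcal F$, $(l,u)\mapsto luF$. As a function of $F$, it therefore attains its maximum on a dense open subset of the irreducible variety $PF_0$.

The map $y\mapsto\exp(y)F_0$ is an $L$-equivariant open immersion $\mathfrak n\to\mathcal F$. Since $\mathfrak p$ and $\mathfrak p_u$ are graded, $\exp(\mathfrak n\cap\mathfrak p)F_0$ is dense in $PF_0$, and $\exp(\mathfrak n\cap\mathfrak p_u)F_0$ is dense in $P_uF_0$. Choose $y_0\in\mathfrak n\cap\mathfrak p$ so that the maximum is attained at $\exp(y_0)F_0$.

As $\mathfrak n\cap\mathfrak p_u$ is an ideal in the nilpotent algebra $\mathfrak n\cap\mathfrak p$, we have
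$$\exp(y_0+\mathfrak n\cap\mathfrak p_u)F_0=\exp(y_0)\exp(\mathfrak n\cap\mathfrak p_u)F_0 .$$
This set is dense in $\exp(y_0)P_uF_0=P_u\exp(y_0)F_0$. Hence $\dim\mathcal Z=\dim LP_u\exp(y_0)F_0\ge\dim LP_uF$. ∎

*Proof of Proposition 3.1.* Suppose that $c(F),c(\bar F)\le m$. The lemma gives sets $\mathcal Z,\bar{\mathcal Z}$ of codimension at most $m$.

**Step 1: approximate Hodge symmetry.** Let $i\in I$. The linear map $y\mapsto y_{i'i}$ sends $\mathfrak n$ onto the space of all matrices in case (L). In case (S) its image is the space of symmetric matrices ($w$ odd) or alternating matrices ($w$ even). In each of these spaces, the locus of rank at most $\min(h^i,h^{i'})-k$ has codimension at least $\binom k2$.

An element of $\mathfrak n\cap\mathfrak p$ has its block $y_{i'i}$ mapping $W_t\cap D^i$ into $W_t\cap D^{i'}$. So on $\mathcal Z$ the rank of $y_{i'i}$ is at most $h^i-(e^i_t-e^{i'}_t)$. The same reasoning applies to $\bar{\mathcal Z}$. Since $\binom{\delta+1}2>m$, we obtain
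$$e^i_t-e_t^{i'}\le\delta+\epsilon_i,\qquad \bar e^i_t-\bar e_t^{i'}\le\delta .$$
By (2),
$$(2a-w)(e^{a'}_t-e^a_t)=\sum_{i\in I\setminus\{a\}}(2i-w)(e^i_t-e^{i'}_t)+\sum_{i\in I}(2i-w)(\bar e^i_t-\bar e^{i'}_t).$$
The right side is at most $2\delta\Lambda+\theta-(2a-w)(\delta+\epsilon_a)$. So (1) gives
$$e^{a'}_t-e^a_t\ \le\ \tfrac14h^a-\delta-\epsilon_a\ \le\ \tfrac14h^{a'}-\delta\quad\text{for all }t. \tag{3}$$

Let $[i,j]$ be the dimension of the space of flag-preserving maps $D^i\to D^j$. Then
$$[i,j]=\sum_t(e^i_t-e^i_{t-1})\,e^j_t=\sum_t(e^j_t-e^j_{t-1})(h^i-e^i_{t-1}),\qquad [i,i]\ge\tfrac12h^i(h^i+1).$$
Inserting (3) into the first and second expression, respectively, gives
$$[a',a]\ge[a',a']-(\tfrac14h^{a'}-\delta)h^{a'},\qquad [a',a]\ge[a,a]-(\tfrac14h^a-\delta)h^a .$$
Therefore
$$2[a',a]-[a',a']\ge2\delta h^{a'},\qquad 2[a',a]-[a,a]\ge(2\delta+\tfrac12)h^a. \tag{4}$$

**Step 2: composing blocks.** Put $\mathcal H=\operatorname{Hom}(D^a,D^{a'})$. In case (L), define
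$$\Pi:\mathfrak n\to\mathcal R=\mathcal H^4,\qquad \Pi(y)=(y_{a'a},\ y_{a'b}y_{ba},\ y_{a'b'}y_{b'a},\ y_{a'b'}y_{b'b}y_{ba}).$$

In case (S), identify $\mathcal H$ with the space of bilinear forms on $D^a$, and let $\mathcal S\subset\mathcal H$ be the subspace of $(-1)^{w+1}$-symmetric forms. The block $y_{a'b'}$ is minus the adjoint of $y_{ba}$, so the first and last components above lie in $\mathcal S$. We omit the third component and obtain $\Pi:\mathfrak n\to\mathcal R=\mathcal S\oplus\mathcal H\oplus\mathcal S$.

The map $\Pi$ is $L$-equivariant. The group $L$ acts on $\mathcal R$ through $L'=\mathrm{GL}(D^a)\times\mathrm{GL}(D^{a'})$ in case (L), and through $L'=\mathrm{GL}(D^a)$ in case (S).

Let $\mathcal H_-\subset\mathcal H$ consist of the maps sending $W_t\cap D^a$ into $W_{t-1}$ for all $t$. Its codimension is $[a',a]$. In case (S), it consists of the forms vanishing on $(W_t\cap D^a)\times(W_{s+1-t}\cap D^a)$ for all $t$. In a basis adapted to the flag, this is the vanishing of a symmetric set of $[a',a]$ matrix entries. So $\mathcal S\cap\mathcal H_-$ has codimension at least $\frac12([a',a]-h^a)$ in $\mathcal S$.

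Let $\mathcal R_-\subset\mathcal R$ consist of the tuples with all components in $\mathcal H_-$. Then
$$\Pi(\mathcal Z)\subset L'\cdot(\Pi(y_0)+\mathcal R_-).$$
The components of $\Pi(y_0)$ preserve the flags. Hence $\Pi(y_0)+\mathcal R_-$ is stable under the subgroup of $L'$ that preserves the flags and acts trivially on their graded pieces. That subgroup has codimension $[a,a]+[a',a']$ in case (L), and $[a,a]$ in case (S). By (4), the codimension $c_1$ of $\Pi(\mathcal Z)$ in $\mathcal R$ satisfies
$$\begin{aligned}
\text{(L)}\quad c_1&\ge4[a',a]-[a,a]-[a',a']\ \ge\ 2\delta(h^a+h^{a'}),\\
\text{(S)}\quad c_1&\ge2[a',a]-h^a-[a,a]\ \ge\ (2\delta-\tfrac12)h^a .
\end{aligned} \tag{5}$$

**Step 3: returning to $\mathfrak n$.** Let $k$ be the larger of $\dim\ker y_{ba}$ and $\dim\operatorname{coker}y_{a'b'}$ at a general point of $\mathcal Z$. Since $h^b\ge h^a$ and $h^{b'}\ge h^{a'}$, the corresponding rank condition has codimension at least $k^2$. So $k\le\sqrt m\le\frac34\delta$.

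Project $\mathfrak n$ to the blocks $(y_{ba},y_{a'b'})$, and consider the fibre over a general point of the image of $\mathcal Z$. On this fibre $\Pi$ is linear in the remaining blocks, and its components depend on independent blocks.

In case (L), the four components have cokernels of dimension at most $0$, $kh^{a'}$, $kh^a$ and $k(h^a+h^{a'})$. In case (S), the three components have cokernels of dimension at most $0$, $kh^a$ and $kh^a$.

Taking a preimage under a linear map lowers codimension by at most the dimension of the cokernel. Thus (5) gives
$$\text{(L)}\ \ \operatorname{codim}\mathcal Z\ge2(\delta-k)(h^a+h^{a'}),\qquad \text{(S)}\ \ \operatorname{codim}\mathcal Z\ge\bigl(2(\delta-k)-\tfrac12\bigr)h^a .$$
Since $\delta\ge2$ and $h^a\ge8\delta$, both bounds are at least $\frac14\delta h^a\ge2\delta^2>m$. This is a contradiction. ∎

## 4. Subvarieties with full monodromy

We need Serre's theorem on Frobenius tori [S2], and we include the proof.

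Let $X_0$ be a smooth projective variety over a number field $K$. Let $M_q$ be the Zariski closure of the Galois image on $H^w(X_{0,\bar K},\mathbb Q_q)$; it is not assumed reductive. For a place $v$ of good reduction, let $\tau(v)$ be the rank of the multiplicative group generated by the Frobenius eigenvalues $\alpha_1,\dots,\alpha_r$ at $v$.

**Lemma 4.1.** *The dimension $\tau$ of a maximal torus of $M_q$ is independent of $q$. After a finite extension of $K$, we have $\tau(v)=\tau$ for a set of places of density one.*

*Proof.* Write $\tau_q$ for that dimension. Clearly $\tau(v)\le\tau_q$ for $v\nmid q$.

Let $v$ have degree one and lie over $p$. The $\alpha_i$ are Weil numbers of weight $w$ and are units away from $p$. Their normalized valuations above $p$ lie in $[0,w]\cap\frac1{r!}\mathbb Z$. By Kronecker's theorem, $\prod\alpha_i^{n_i}$ is a root of unity exactly when $\sum n_i=0$ and all its valuations above $p$ vanish. So the lattice $\Gamma_v\subset\mathbb Z^r$ of such exponents belongs to a finite list independent of $v$. The roots of unity that occur have degree at most $r!$, so they are killed by a fixed integer $e$.

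Consider the elements of $M_q^0$ whose eigenvalues, in some order, satisfy all the relations in $e\Gamma$ for some listed lattice $\Gamma$ of corank less than $\tau_q$. They form a proper closed conjugation-invariant subset of $M_q^0$. Its intersection with the Galois image has Haar measure zero.

By Chebotarev's theorem, $\tau(v)=\tau_q$ for all $v$ with Frobenius in $M_q^0$, apart from a set of density zero. Hence $\tau_q\le\tau_{q'}$ for all $q,q'$. Finally, extend $K$ so that one $M_q$ is connected. ∎

**Proposition 4.2.** *Under the hypotheses of Theorem C, let $Y\subset B_K$ be a geometrically irreducible closed subvariety with $\mathbf H_Y=\mathbf H$. Then $\mathcal B(\mathcal O_{K,S})\cap Y(K)$ is not Zariski dense in $Y$.*

*Proof.* Suppose that this set, $\Sigma$, is dense. We may enlarge $K\subset\mathbb C$ and $S$. In particular, we may assume that all the data spread out smoothly over $\mathcal O_{K,S}$, as does relative de Rham cohomology with its filtration and connection. Whenever $\Sigma$ is partitioned into finitely many subsets, we may replace it by one that is still dense.

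**Step 1: choice of places.** By Faltings's lemma [LV, Lemma 2.3], we may assume that the Frobenius polynomials of $H^w(X_x)$ outside $S$ are independent of $x\in\Sigma$.

Extend $K$ as in Lemma 4.1. There is then an odd prime $p$, totally split in $K$ and not below $S$, such that $\tau(v)=\tau$ for all $v\mid p$. This holds for all $x\in\Sigma$ simultaneously, since $\tau(v)$ and $\tau$ depend only on the Frobenius polynomials.

Fix an identification $\overline{\mathbb Q}_p=\mathbb C$. The inclusion $\sigma:K\subset\mathbb C$ and its complex conjugate $\bar\sigma$ define places $v,\bar v$ above $p$, possibly equal. We may assume that all points of $\Sigma$ are congruent modulo $v$ and modulo $\bar v$.

Let $D_v$ be the functor $D_{\rm cris}$ at $v$, with coefficients in $\overline{\mathbb Q}_p$. Since $K_v=\mathbb Q_p$, its values are filtered vector spaces over $\overline{\mathbb Q}_p$ with a linear Frobenius $\varphi$.

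**Step 2: flags.** Put $H_x=H^w(X_{x,\bar K},\overline{\mathbb Q}_p)$, and let $V_x\subset H_x$ be the étale realization of $\mathcal V$.

In case (L), choose a Jordan–Hölder series of $V_x$. In case (S), choose a maximal chain of totally isotropic subrepresentations and adjoin their orthogonal complements. The middle graded piece then has no nonzero isotropic subrepresentation. Each of its subrepresentations is therefore nondegenerate and splits off.

In both cases, all graded pieces are semisimple. The semisimplification of $H_x$ is independent of $x$, by Chebotarev and Brauer–Nesbitt. So we may assume that the graded representations $\operatorname{gr}V_x$ are all isomorphic.

In case (S), the isomorphisms can be chosen to preserve the forms. Indeed, replace an isomorphism $\gamma$ by $\gamma\beta^{-1}$, where $\beta$ is a square root of $\gamma^*\gamma$ that is a polynomial in $\gamma^*\gamma$.

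**Step 3: the grading.** Fix $x_0\in\Sigma$. Put $D=D_v(V_{x_0})$, with Hodge filtration $F$ and with the flag $W_\bullet$ induced by Step 2.

The functor $D_v$ is a fibre functor on the Tannakian category generated by the global representation $H_{x_0}$. Its automorphism group $M$ is isomorphic to the Zariski closure of the global Galois image, because the coefficient field is algebraically closed. The group $M$ contains $\varphi$ and preserves $W_\bullet$. In case (S) it acts on $D$ by similitudes.

Let $T$ be the identity component of the Zariski closure of the group generated by the semisimple part of $\varphi$. By Katz–Messing [KaM], the crystalline and étale Frobenius polynomials agree. So $\dim T=\tau(v)=\tau$, and $T$ is a maximal torus of $M$.

The Hodge filtration is an exact tensor filtration of $D_v$. In characteristic zero, any such filtration is split by a cocharacter of $M$ [Z]. Conjugate this cocharacter by an element of $M^0$ to a cocharacter of $T$, and let $D=\bigoplus D^i$ be the resulting grading. It has three properties.

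* Each $D^i$ is a sum of generalized eigenspaces of $\varphi$, since $T$ acts on each generalized eigenspace by a character.
* $(D,W_\bullet)$ is a configuration with $\dim D^i=h^i$.
* $F\in M^0F_0\subset PF_0$, since $M^0$ acts on $D$ through scalar multiples of elements of $P$.

In particular, the $e^i_t$ are the Hodge numbers of $W_t$.

The same construction at $\bar v$ gives $\bar D$ and $\bar F$. Passing to $\bar\sigma$ exchanges the $\xi$- and $\bar\xi$-eigenspaces in algebraic de Rham cohomology. So $\dim\bar D^i=h^{i'}$ by Hodge symmetry.

**Step 4: purity.** Consider the determinant of the $t$-th subrepresentation of $V_{x_0}$. It is a character which is crystalline above $p$ and pure of weight $w\dim W_t$. It therefore comes from an algebraic Hecke character of that weight [S1, Chapters II and III]. The exponents of such a character at two conjugate embeddings add up to the weight. Thus
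$$\sum_i i\,(e^i_t+\bar e^i_t)=w\dim W_t,$$
which is (2).

By Proposition 3.1, one of $c(F),c(\bar F)$ exceeds $m$. Complex conjugation identifies the families over $Y_\sigma(\mathbb C)$ and $Y_{\bar\sigma}(\mathbb C)$ antiholomorphically, compatibly with $g$. So the monodromy hypothesis and the bound $m$ hold at both embeddings. The remaining steps do not use (N), so we may assume that $c(F)>m$.

**Step 5: locating the $p$-adic periods.** Let $\Omega$ be the closed polydisc of radius $|p|$ about $x_0$ in $B^{\rm an}_{K_v}$, in integral local coordinates. It contains $\Sigma$. The Gauss–Manin connection is trivial on $\Omega$. Parallel transport identifies $D_v(V_x)$ with $D$ for $x\in\Sigma$, compatibly with $\varphi$ and the cup product [LV, §3]. This gives a rigid analytic period map $\Phi_v:\Omega\to\mathcal F$. We claim that
$$\Phi_v(\Sigma)\subset LP_u\cdot F. \tag{6}$$

Let $x\in\Sigma$, and let $W^x_\bullet$ be its flag, transported to $D$. Step 2 gives an isomorphism $\gamma:\operatorname{gr}^{W^x}D\to\operatorname{gr}^WD$. It commutes with $\varphi$, preserves the forms in case (S), and carries the filtration induced by $\Phi_v(x)$ to the one induced by $F$.

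The $D^i$ are sums of generalized eigenspaces of $\varphi$. So $W^x_\bullet$ is graded, and $\gamma$ preserves the grading. Choose graded splittings of both flags, isometric in case (S). Then $\gamma$ lifts to an element $l\in L$ with $lW^x_\bullet=W_\bullet$.

Now $l\Phi_v(x)$ and $F$ induce the same filtration on $\operatorname{gr}^WD$. Any two parabolic subgroups share a maximal torus. So each of these two filtrations is the image of the common induced filtration under some splitting $\operatorname{gr}^WD\to D$, isometric in case (S). The two splittings differ by an element of $P_u$. This proves (6).

**Step 6: Ax–Schanuel.** This step adapts [LV, Lemma 9.3]. Let $Z$ be the closure of $LP_uF$, and work over a finite extension of $\mathbb Q_p$ over which everything is defined.

The affinoid $\Phi_v^{-1}(Z)\cap Y^{\rm an}$ has finitely many irreducible components. One of them, $C$, contains a Zariski dense subset of $\Sigma$. Choose $x_1\in C\cap\Sigma$ smooth on $Y$, and an affine neighbourhood $Y'$ of $x_1$ in $Y$. Let $J\subset\widehat{\mathcal O}_{Y,x_1}$ be the ideal of $\Phi_v^{-1}(Z)$.

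The domain $\mathcal O(C)$ injects into its completion at $x_1$, and $C$ is Zariski dense in $Y$. Hence the map
$$\mathcal O(Y')\to\widehat{\mathcal O}_{Y,x_1}/J \tag{7}$$
is injective. On each finite-dimensional subspace of $\mathcal O(Y')$, injectivity is detected modulo a power of the maximal ideal. So (7) remains injective over $\mathbb C$.

Transport $Z$ to a subvariety $Z_1$ of the flag variety of the de Rham fibre at $x_1$. The $p$-adic and complex period maps based at $x_1$ have the same Taylor series, since both are computed from the algebraic Gauss–Manin connection. So $J$ is generated by the equations of the complex analytic germ $\Phi_{\mathbb C}^{-1}(Z_1)$ in $Y$. By (7) and the analytic Nullstellensatz, some irreducible component $C_1$ of this germ is Zariski dense in $Y$.

At a general point, $C_1$ contains the local fibre of $\Phi_{\mathbb C}$. Therefore
$$\operatorname{codim}_YC_1\le m<\operatorname{codim}Z_1 .$$

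We apply the theorem of Bakker and Tsimerman [BT, Theorem 1.1] in the following form. Let $\check{\mathcal D}$ be the $\mathbf H_Y(\mathbb C)$-orbit of the Hodge filtration of $\mathbb V$, and let $Z_2\subset\check{\mathcal D}$ be a closed algebraic subset. Consider the preimage of $Z_2$ under a local period map on the smooth locus of $Y$. Then every component of this preimage of codimension less than $\operatorname{codim}Z_2$ lies in a proper algebraic subvariety of $Y$.

Since $\mathbf H_Y=\mathbf H$, the variety $\check{\mathcal D}$ maps equivariantly onto the relevant component of $\mathcal F$. So the preimage $Z_2$ of $Z_1$ has codimension greater than $m$. It follows that $C_1$ is not Zariski dense, a contradiction. ∎

## 5. Proofs of Theorems C and B

*Proof of Theorem C.* Let $\mathbf G$ be the generic Mumford–Tate group of $\mathbb V$; it commutes with $g$. By the Deligne–André theorem [A], $\mathbf H_Y$ is normal in $\mathbf G^{\rm der}$ whenever $Y$ is Hodge generic.

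The image of $\mathbf G^{\rm der}_{\mathbb C}$ in $\mathrm{GL}(\mathcal V)$ normalizes the simple irreducible image of $\mathbf H_{\mathbb C}$, so the two images are equal. By Galois conjugation, a nontrivial $\mathbb Q$-subgroup of $\mathbf G$ acts nontrivially on $\mathcal V$. Hence each $\mathbb Q$-simple factor of $\mathbf G^{\rm der}$ surjects onto this nonabelian image. Distinct factors commute, so there is only one. Thus $\mathbf G^{\rm ad}$ is $\mathbb Q$-simple and $\mathbf H=\mathbf G^{\rm der}$.

The Lie algebra of $\mathbf H$ has a nonzero component of Hodge type $(k,-k)$ with $k=2a-w\ge3$. So $\mathbb V$ has level at least $3$ in the sense of [BKU1]. For variations of level at least $3$ with $\mathbf G^{\rm ad}$ simple, [BKU1, Theorem 1.5] states that the Hodge locus of positive period dimension is a finite union of strict special subvarieties.

Let $E$ be the Zariski closure of the union of all irreducible $Y\subset B_{\mathbb C}$ with $\mathbf H_Y\ne1$ and $\mathbf H_Y\neq\mathbf H$. Each such $Y$ has positive period dimension and is not Hodge generic. So $E\ne B_{\mathbb C}$.

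The dimension of $\mathbf H_Y$ can be computed from the $\ell$-adic étale local system. Hence $E$ is stable under $\operatorname{Aut}(\mathbb C/K_0)$, and so it is defined over $K_0$.

Let $Y\not\subset E$ be a component of the closure of the integral points. Its rational points are dense, so it is geometrically irreducible. Proposition 4.2 excludes $\mathbf H_Y=\mathbf H$. So $\mathbf H_Y=1$. ∎

*Proof of Theorem B.* Take the universal smooth member of $|\mathcal L^d|$, with $w=\dim Q-1\ge3$, $g=1$ and $\xi=1$. Then $\mathcal V$ is the vanishing cohomology.

By the Lefschetz theorem and Hirzebruch–Riemann–Roch,
$$h^i=\kappa_{w,i}\,(\mathcal L^{w+1})\,d^{w+1}+O(d^w),$$
where $\kappa_{w,i}$ depends only on $w$ and $i$. The case of projective space shows that the numbers $(w+1)!\,\kappa_{w,i}$ are the Eulerian numbers. These are positive and decrease strictly away from the centre.

The monodromy is absolutely irreducible, and is either finite or Zariski dense in the symplectic or orthogonal group [D1, §4.4]. If it were finite, the Hodge decomposition would be flat, contradicting irreducibility. So (S) holds.

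Take $b=\lfloor w/2\rfloor+1$, $a=b+1$ and $m=\dim|\mathcal L^d|$. Then $\delta=O(d^{(w+1)/2})$, so (N) holds for large $d$. The period map is nonconstant, so Theorem C gives the result. ∎

## 6. The criterion for hypersurfaces

Put $N=n+2$, and let $B$ be the space of nonsingular forms $f$ of degree $d$ in $N$ variables. The Jacobian ring $R$ of $f$ has Hilbert series
$$\sum_t r_tz^t=(1+z+\dots+z^{d-2})^N .$$
The sequence $(r_t)$ is symmetric and unimodal about $N(d-2)/2$. Put
$$\nu=\binom{d+N-1}d,\qquad m=r_d=\nu-N^2 .$$

In both families below, the period map is constant on $\mathrm{GL}_N$-orbits, so its rank is at most $m$. By Griffiths's residue calculus, its differential includes a multiplication map $R_d\to\operatorname{Hom}(R_t,R_{t+d})$ with $R_t,R_{t+d}\ne0$. This map is injective by Macaulay's theorem [V, Chapter 6]. All orbits have the same dimension and are closed in $B$. Consequently:

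**(T)** *An irreducible subvariety of $B_{\mathbb C}$ on which the period map is constant lies in one $\mathrm{GL}_N$-orbit.*

### 6.1. Dimension $n\ge3$

Take the universal hypersurface, with $w=n$, $Q=\mathbb P^{n+1}$, $g=1$ and $\xi=1$. Here $h^i=r_{(n+1-i)d-N}$. Condition (S) holds as in the proof of Theorem B.

Put $b=\lfloor n/2\rfloor+1$ and $a=b+1$. Then $h^b\ge h^a$ by unimodality, and
$$h:=h^a=r_t,\qquad t=(\lceil n/2\rceil-1)d-N .$$
The largest value of $2i-n$ with $h^i\neq0$ is $\lambda=N-2\lceil N/d\rceil$. Inequality (1) becomes
$$h\ge C(\lambda)\,\delta,\qquad C(\lambda)=\begin{cases}\frac23(\lambda+1)^2&n\text{ odd},\\[2pt] \frac12\lambda(\lambda+2)&n\text{ even}.\end{cases} \tag{8}$$
We prove (8) by induction on $n$ in steps of two.

**Base cases.** For $n=3,4$ we have $h=\binom{d-1}{n+1}$, with $C=32/3$ and $C=12$ respectively. We have $\delta<1+\sqrt{2\nu}$, and the ratio $(1+\sqrt{2\nu})/h$ decreases with $d$. So two checks suffice.

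* At $(n,d)=(3,15)$, we have $1+\sqrt{2\nu}<90$ and $h=1001>960$.
* At $(n,d)=(4,16)$, we have $1+\sqrt{2\nu}<203$ and $h=3003>2436$.

For $n=5,6$ and $d\ge n+2$, we have $C=24$ and $t\ge d$. So $h\ge m\ge1667$, and therefore $h\ge24(1+\sqrt{2m})$.

The remaining base cases are these.

| $(n,d)$ | $\lambda$ | $m$ | $\delta$ | $C(\lambda)\delta$ | $h$ |
|---|---|---|---|---|---|
| (5,6) | 3 | 875 | 42 | 448 | 455 |
| (6,7) | 4 | 3368 | 83 | 996 | 1708 |
| (7,5) | 5 | 1206 | 50 | 1200 | 2598 |
| (8,5) | 6 | 1902 | 62 | 1488 | 1902 |
| (8,6) | 6 | 4905 | 100 | 2400 | 22110 |
| (9,4) | 5 | 880 | 42 | 1008 | 2277 |
| (10,4) | 6 | 1221 | 50 | 1200 | 1221 |
| (15,3) | 5 | 680 | 37 | 888 | 2380 |
| (18,3) | 6 | 1140 | 48 | 1152 | 4845 |

Every pair in Theorem A with $n\ge3$ is obtained from a base case by repeatedly replacing $n$ with $n+2$.

**Induction step.** Mark the quantities for $(n+2,d)$ with a superscript $+$. We have $t^+=t+d-2\le N(d-2)/2$, so
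$$h^+\ge\sum_{j=0}^{d-2}(j+1)\,r_{t+d-2-j}\ge\binom d2h .$$
Also $\lambda^+\in\{\lambda,\lambda+2\}$, so $C(\lambda^+)\le\frac94C(\lambda)$.

Suppose $d\ge4$. Then $\nu\ge\binom{N+3}4\ge2N^2$, so $\nu\le2m$. Hence
$$m^+\le\nu^+\le2(1+d/N)^2m\le(d-2)^2m.$$
The last inequality uses $N\ge5$ if $d\ge5$, and $N\ge11$ if $d=4$. So $\delta^+\le(d-2)\delta$. Since $\frac94(d-2)\le\binom d2$, inequality (8) persists.

Suppose $d=3$. Then $N\ge17$ and $m=\binom N3$, so $m^+\le1.44\,m$. Hence $\delta^+\le1.2\,\delta+1\le\frac43\delta$. Since $\frac94\cdot\frac43=\binom32$, inequality (8) persists.

### 6.2. Surfaces

A surface has only three Hodge numbers in degree two, so we use the cyclic covers studied by Carlson and Toledo [CT]. Let $\zeta=e^{2\pi i/d}$ and $K_0=\mathbb Q(\zeta)$. Take the threefolds
$$\{z^d=f(x_0,\dots,x_3)\}\subset Q=\mathbb P^4,\qquad g(z)=\zeta z,\qquad \xi=\zeta^{\lfloor d/2\rfloor}.$$

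**Monodromy.** The discriminant is irreducible, so $\pi_1(B(\mathbb C))$ is generated by mutually conjugate meridians. A meridian acts on $\mathcal V$ as a symplectic transvection if $d$ is even. If $d$ is odd, it acts as a unitary complex reflection with nonreal eigenvalue [CT, §§3, 6].

The loop $u\mapsto e^{2\pi iu}f$ acts by the scalar $\xi^{\pm1}\ne1$. So $\mathcal V$ has no nonzero invariant vectors, and the vanishing vectors span it.

A group generated by such transformations, along a spanning set of vectors forming one orbit, is either finite or Zariski dense in the symplectic, respectively projective unitary, group [CT, Theorem 3.1 and §7]. It is not finite, because the period map is nonconstant. So (S) holds for even $d$, and (L) holds for odd $d$.

**Hodge numbers.** Put $j=\lceil d/2\rceil$ and $j_0=\lfloor d/2\rfloor$. The residue calculus gives
$$(h^3,h^2,h^1,h^0)=(r_{j-4},\ r_{d+j-4},\ r_{d+j_0-4},\ r_{j_0-4}).$$
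For $u\in\{j,j_0\}$ we have
$$r_{u-4}=\binom{u-1}3,\qquad r_{d+u-4}=\binom{d+u-1}3-4\binom u3 .$$

Take $a=3$ and $b=2$. The inequalities in (N) other than (1) follow from unimodality. We have $\Lambda=4$, and $\theta=0$ for even $d$. For odd $d$,
$$\theta=3\binom{j-2}2+\binom{d+j-2}2-4\binom{j-1}2=(d-2)^2+2 .$$
Inequality (1) reads $3h^3\ge32\delta+4\theta$.

Within each parity class of $d$, the ratio $(1+\sqrt{2\nu})/h^3$ decreases. For odd $d$, so does
$$\frac{\theta}{h^3}=\frac{48}{d-5}\Bigl(1+\frac3{(d-1)(d-3)}\Bigr).$$
It therefore suffices to check $d=100$ and $d=101$. In both cases $1+\sqrt{2\nu}<605$.

* For $d=100$, we have $3h^3=55272>32\cdot605$.
* For $d=101$, we have $3h^3=58800>58572=32\cdot605+4\cdot9803$.

## 7. Proof of Theorem A

By §6, Theorem C applies. The set $E\subset B$ constructed in §5 is $\mathrm{GL}_N$-stable, because the family is equivariant. Enlarge $E$ by its Galois conjugates. It then descends to a proper closed subset of $U_{n,d,\mathbb Q}$.

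We first prove finiteness up to projective equivalence over $\bar k$. For this we may enlarge $A$. So assume that $A\subset\mathbb C$ is regular, contains $\mathcal O_{K_0}$, and has trivial Picard group. The last condition is achieved by localizing, since the Picard group of a normal finitely generated domain is finitely generated [La, Chapter 2, §7]. Points of $U_{n,d}(A)$ then lift to forms over $A$ with invertible discriminant.

Let $K$ be the algebraic closure of $\mathbb Q$ in $k$. Then $T=\operatorname{Spec}(A\otimes\mathbb Q)$ is a smooth geometrically connected $K$-variety, possibly a point. Each form under consideration gives a morphism $x:T\to B_K$. The closure $Y_x$ of its image is not contained in $E$. Hence $\mathbf H_{Y_x}$ is $1$ or $\mathbf H$.

**Case 1: $\mathbf H_{Y_x}=1$.** This is the only case when $k$ is a number field. By (T), $Y_x$ lies in one orbit, and that orbit is disjoint from $E$.

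Fix a closed point $t_0\in T$. The forms $x(t_0)$ are integral points outside $E$ over one fixed ring of $S$-integers. By Theorem C and (T), they lie in finitely many orbits. So the forms $x$ do too.

**Case 2: $\mathbf H_{Y_x}=\mathbf H$.** This case is geometric; compare the theorem of Engel, Lin and Tayou [ELT]. The lattice $\mathbb V_{\mathbb Z}$ is a local system of $\mathbb Z[\xi]$-modules, polarized by the cup product. Every eigenspace of $g$ in $x^*\mathbb V_{\mathbb C}$ is an irreducible local system on $T(\mathbb C)$.

By Deligne [D2], only finitely many rational local systems of a given rank on $T(\mathbb C)$ underlie polarizable integral variations of Hodge structure. So there are finitely many possibilities for the constituent $x^*\mathcal V$, and hence for the $\mathbb Q(\xi)$-local system $x^*\mathbb V$. By the Jordan–Zassenhaus theorem, the same holds for the $\mathbb Z[\xi]$-local system $x^*\mathbb V_{\mathbb Z}$.

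By Schur's lemma, two flat $g$-invariant polarizations of such a lattice differ by a totally real element $u\in\mathbb Q(\xi)$. If both have the given discriminant $e$, then $eu$ and $e/u$ are integral. This leaves finitely many $u$ modulo squares of real units. So there are finitely many polarized local systems with $g$-action.

An isomorphism between two of them respects the Hodge structures. Indeed, on each eigenspace it spans the space of flat homomorphisms, so it has pure type by the theorem of the fixed part. This type is $(0,0)$ because the Hodge numbers agree.

Now evaluate at the point of $T(\mathbb C)$ given by $A\subset\mathbb C$. Our forms give only finitely many polarized integral Hodge structures. By [CDK], the locus in $B(\mathbb C)$ with a given polarized integral Hodge structure is algebraic. By (T), it is a finite union of orbits. This completes the proof of finiteness over $\bar k$.

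**Twists.** We follow [JL1]. Return to the original ring $A$. In characteristic zero, the action map
$$\mathrm{PGL}_N\times U_{n,d}\to U_{n,d}\times U_{n,d}$$
is finite and unramified, because smooth hypersurfaces of degree at least $3$ are stable. After localizing $A$, we may assume that this holds over $A$ and that $A$ is regular.

Fix $x\in U_{n,d}(A)$, and let $x'\in U_{n,d}(A)$ be equivalent to $x$ over $\bar k$. The scheme of projective equivalences from $x$ to $x'$ is finite and unramified over $A$. Its dominant components are therefore finite étale over $A$, of degree at most $|\operatorname{Aut}(x_{\bar k})|$, where $\operatorname{Aut}$ denotes the stabilizer in $\mathrm{PGL}_N$.

By the Hermite–Minkowski theorem for arithmetic schemes [HH], $\operatorname{Spec}A$ has only finitely many étale covers of bounded degree. So all such $x'$ become equivalent to $x$ over one finite Galois extension $k_1/k$. Their classes over $k$ inject into the finite set $H^1(\operatorname{Gal}(k_1/k),\operatorname{Aut}(x_{k_1}))$. This proves Theorem A. ∎

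## References

[A] Y. André, *Mumford–Tate groups of mixed Hodge structures and the theorem of the fixed part*, Compositio Math. 82 (1992).

[BKU1] G. Baldi, B. Klingler, E. Ullmo, *On the distribution of the Hodge locus*, Invent. Math. 235 (2024).

[BKU2] G. Baldi, B. Klingler, E. Ullmo, *On the Geometric Zilber–Pink Theorem and the Lawrence–Venkatesh method*, arXiv:2112.13040.

[BT] B. Bakker, J. Tsimerman, *The Ax–Schanuel conjecture for variations of Hodge structures*, Invent. Math. 217 (2019).

[CDK] E. Cattani, P. Deligne, A. Kaplan, *On the locus of Hodge classes*, J. Amer. Math. Soc. 8 (1995).

[CT] J. Carlson, D. Toledo, *Discriminant complements and kernels of monodromy representations*, Duke Math. J. 97 (1999).

[D1] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

[D2] P. Deligne, *Un théorème de finitude pour la monodromie*, Progr. Math. 67 (1987).

[ELT] P. Engel, A. Lin, S. Tayou, *Shafarevich's conjecture for families of hypersurfaces over function fields*, arXiv:2410.06387.

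[ELV] J. Ellenberg, B. Lawrence, A. Venkatesh, *Sparsity of integral points on moduli spaces of varieties*, arXiv:2109.01043.

[HH] S. Harada, T. Hiranouchi, *Smallness of fundamental groups for arithmetic schemes*, J. Number Theory 129 (2009).

[Ji] C. Ji, *Effectivity for bounds on points of good reduction in the moduli space of hypersurfaces*, arXiv:2401.04981.

[JL1] A. Javanpeykar, D. Loughran, *Complete intersections: moduli, Torelli, and good reduction*, Math. Ann. 368 (2017).

[JL2] A. Javanpeykar, D. Loughran, *Good reduction of Fano threefolds and sextic surfaces*, Ann. Sc. Norm. Super. Pisa 18 (2018).

[JLi] A. Javanpeykar, D. Litt, *Integral points on algebraic subvarieties of period domains: from number fields to finitely generated fields*, arXiv:1907.13536.

[KaM] N. Katz, W. Messing, *Some consequences of the Riemann hypothesis for varieties over finite fields*, Invent. Math. 23 (1974).

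[KrM] T. Krämer, M. Maculan, *Arithmetic finiteness of very irregular varieties*, arXiv:2310.08485.

[La] S. Lang, *Fundamentals of Diophantine Geometry*, Springer, 1983.

[LS] B. Lawrence, W. Sawin, *The Shafarevich conjecture for hypersurfaces in abelian varieties*, Ann. of Math. 202 (2025).

[LV] B. Lawrence, A. Venkatesh, *Diophantine problems and $p$-adic period mappings*, Invent. Math. 221 (2020).

[S1] J.-P. Serre, *Abelian $\ell$-adic Representations and Elliptic Curves*, Benjamin, 1968.

[S2] J.-P. Serre, *Lettres à Ken Ribet du 1/1/1981 et du 29/1/1981*, Œuvres IV, no. 133.

[V] C. Voisin, *Hodge Theory and Complex Algebraic Geometry II*, Cambridge University Press, 2003.

[Z] P. Ziegler, *Graded and filtered fiber functors on Tannakian categories*, J. Inst. Math. Jussieu 14 (2015).
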